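\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\lap}{\Delta}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\partial}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{ass}{Assumption}
\newtheorem{definition}{Definition}
\newtheorem{rem}{Remark}

\begin{document}
\title[Third derivatives and degenerate points]{Third Derivatives and Degenerate Free Boundary Points in the No-Sign Obstacle Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study
$$
\lap u=f\chi_{\{u\ne0\}}\quad\textup{in }B_1\subset\R^n,
$$
where both $u$ and $f$ may change sign. We show that $D^2u$ has bounded variation for every Lipschitz $f$. If $f$ is H\"older continuous and bounded away from zero, it suffices that the Newtonian potential of $f$ has a Hessian of bounded variation. For real analytic $f\not\equiv0$ we show that the free boundary is an analytic hypersurface near its points in $\{f=0\}$, except on a closed set of Hausdorff dimension at most $n-2$. This bound is sharp. Consequently, the boundary of a non-scattering Lipschitz obstacle with analytic contrast is analytic outside a set of dimension $n-2$, with no non-vanishing assumption on the incident wave.
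\end{abstract}
\maketitle

\section{Introduction}
This paper addresses two questions that the $C^{1,1}$ theory of the no-sign obstacle problem leaves open. Are the third derivatives of a solution measures? And what does the free boundary look like where the right hand side vanishes?

Let $n\ge2$. We call $u$ a solution if $u\in W^{2,p}_{\rm loc}(B_1)$ for all $p<\infty$ and
\begin{equation}\label{main}
Lu:=\lap u+qu=f\chi_{\{u\ne0\}}\quad\textup{a.e. in }B_1 .
\end{equation}
Here $u$, $f$ and $q$ are real valued. The term $qu$ is included for the application to scattering. We write
$$
\Lambda=\{u=|\nabla u|=0\},\qquad \Omega=B_1\setminus\Lambda,\qquad \Gamma=\dd\Omega\cap B_1,
$$
and call a point of the free boundary $\Gamma$ \emph{degenerate} if $f$ vanishes there.

The solution $\frac12(x_n)_+^2$ shows that $D^2u$ can jump, so $D^3u$ is at best a measure. Degenerate points occur in the classical obstacle problem when the Laplacian of the obstacle has zeros. They also occur in scattering theory, where $f$ is a multiple of an oscillating incident wave.

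\subsection{Known results}
For $f=1$ and $q=0$, Sakai \cite{Sa} described all planar free boundaries. Caffarelli, Karp and Shahgholian \cite{CKS} proved in all dimensions that $u\in C^{1,1}$ and that $\Gamma$ is regular where $\Lambda$ is thick. After work of Petrosyan and Shahgholian \cite{PS}, Andersson, Lindgren and Shahgholian \cite{ALS} showed that $u\in C^{1,1}$ whenever the Newtonian potential of $f$ is $C^{1,1}$. They also proved regularity at thick, non-degenerate points for Dini continuous $f$.

For the classical obstacle problem, Brezis and Kinderlehrer \cite{BK} proved that $\lap u\in BV$. This does not control $D^3u$, since singular integrals are unbounded on measures. We know of no earlier bound for the full Hessian, even when $f=1$ and $u\ge0$. Our first result is a third order counterpart of the theorem of \cite{ALS}. Here $N$ is the fundamental solution, $\lap N=\delta_0$.

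\begin{thm}[$BV$-regularity of the Hessian]\label{BV}
Let $q=0$ and $0<\alpha\le1$, and let $u$ solve \eqref{main}. Put $v=N*(f\chi_{B_1})$ and $M=\|u\|_{L^1(B_1)}+\|f\|_{C^{0,\alpha}(B_1)}$. Then
$$
|D^3u|(B_{1/2})\le C\Big(|D^3v|(B_{7/8})+M\int_{B_1}\big(M/|f|\big)^{\frac1\alpha-1}dx\Big),
$$
where $C=C(n,\alpha)$ and the integrand is read as $1$ if $\alpha=1$. In particular, for every Lipschitz $f$,
$$
|D^3u|(B_{1/2})\le C_n\big(\|u\|_{L^1(B_1)}+\|f\|_{C^{0,1}(B_1)}\big).
$$
\end{thm}

The condition on $D^3v$ is necessary, since $v$ plus a large constant is a solution.

The regularity theory just described requires $f\ne0$ at the free boundary point. So does the fine analysis of singular points of non-negative solutions by Figalli and Serra \cite{FS} and by Franceschini and Zato\'n \cite{FZ}. The results on degenerate points that we know of concern the plane or particular forcing terms; see \cite{CR,Ye,Liu}. Our second result covers every analytic $f$ in every dimension.

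\begin{thm}[Regularity at degenerate points]\label{deg}
Let $q$ and $f\not\equiv0$ be real analytic in $B_1$, and let $u$ solve \eqref{main}. There is a relatively closed set $S\subset\Gamma\cap\{f=0\}$ with
$$
\dim_{\HH}S\le n-2
$$
such that, near every degenerate point outside $S$, the sets $\Gamma$ and $\{f=0\}$ coincide and form a real analytic hypersurface.
\end{thm}

\begin{cor}\label{ess}
Under the same assumptions, $\Gamma$ is a real analytic hypersurface near every point of $\Gamma\setminus S$ at which $\Lambda$ has positive upper density. This includes every point of the measure theoretic boundary of $\Omega$ outside $S$.
\end{cor}

Cakoni and Vogelius \cite{CV} and Salo and Shahgholian \cite{SS} used free boundary methods to prove regularity of non-scattering obstacles at points where the incident wave and the contrast do not vanish. We can dispense with both conditions.

\begin{cor}\label{scat}
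Let $\mathcal D\subset\R^n$ be a bounded Lipschitz domain with connected exterior. Let $m$ be real and bounded. Assume that $m$ is real analytic near $\dd\mathcal D$ and is not identically zero near any point of $\dd\mathcal D$. Let $\omega>0$, and let $u^i\not\equiv0$ solve $\lap u^i+\omega^2u^i=0$ in $\R^n$. If the outgoing solution of
$$
\lap u^s+\omega^2(1+m\chi_{\mathcal D})u^s=-\omega^2m\,u^i\chi_{\mathcal D}
$$
has zero far field, then $\dd\mathcal D$ is real analytic outside a closed set of Hausdorff dimension at most $n-2$.
\end{cor}

\begin{rem}
The bound $n-2$ in Theorem \ref{deg} is attained by $u=(x_1)_+^2(x_2)_+^2$, with $q=0$ and $f=2(x_1^2+x_2^2)$.

Analyticity cannot be replaced by smoothness, even if $f$ has only zeros of finite order. Let $\gamma(x')\ge0$ be smooth and small in $C^2$, and let its zero set $K$ be nowhere dense and of positive measure. Put
$$
f=\lap(x_n^2-\gamma^2)^2,\qquad u=(x_n^2-\gamma^2)_+^2 .
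$$
Then $\dd_n^2f>0$. Every point of $K\times\{0\}$ is degenerate, and $\Gamma$ is not a hypersurface near any of them.
\end{rem}

\begin{rem}
Two things are not achieved here. Theorem \ref{deg} and Corollary \ref{ess} say nothing about points where $f\neq0$ and $\Lambda$ has density zero. We also do not know whether $D^2v\in BV$ alone implies $D^2u\in BV$.
\end{rem}

\subsection{Notation and assumptions}
We write $B_r(x)$ for open balls, $B_r=B_r(0)$, and $|\mu|$ for the total variation of a measure. The function $f$ is always continuous and $q$ is locally bounded. Constants $c,C>0$ may change from line to line. In Section \ref{secBV} they depend only on $n$ and $\alpha$. In Section \ref{secUC}, Section \ref{secdeg} and the Appendix they may depend on $u$, $f$ and $q$, but not on the centers and radii involved. There we use the following local assumption.

\begin{ass}\label{flat}
The functions $f$ and $q$ are real analytic and $f=a\,d^k$. Here $k\ge1$ is an integer, $a>0$ is analytic, and $d$ is the signed distance to an analytic hypersurface $Z$. We put $\kappa=k+2$. Centers $y$ lie in a fixed compact part of $Z$, and radii are at most a small $r_0$.
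\end{ass}

\section{Discussion and background}
We begin with the known results that we need.

\begin{definition}
Let $0<\beta<1$. A ball $B_r(x)$ is \emph{regular} if, in some orthonormal coordinates, $\Lambda$ agrees in $B_r(x)$ with $\{y_n\le\varphi(y')\}$, where $\varphi:\R^{n-1}\to\R$ satisfies $|\nabla\varphi|\le1$ and $r^\beta[\nabla\varphi]_{C^{0,\beta}}\le1$.
\end{definition}

Balls that do not meet $\Gamma$ are regular, and so are balls contained in a regular ball.

\begin{thm}\label{thick}
For $0<\alpha\le1$ there is $\beta=\beta(n,\alpha)\in(0,\alpha)$ with the following property. Given $K,\delta>0$ there is $r_1=r_1(n,\alpha,K,\delta)>0$, and for each $r\le r_1$ there is $\eta=\eta(n,\alpha,K,\delta,r)>0$, such that the conditions
$$
q=0,\quad \|u\|_{L^\infty(B_1)}+\|f\|_{C^{0,\alpha}(B_1)}\le K,\quad f(0)=1,\quad 0\in\Gamma,\quad |\Lambda\cap B_r|\ge\delta r^n
$$
imply that $B_\eta$ is regular.
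\end{thm}

This combines two results. By \cite[Theorem 2 and its proof]{ALS}, $u$ is non-negative and has a thick zero set in a ball of controlled size. The $C^{1,\beta}$ estimate for non-negative solutions with H\"older right hand side then applies; see \cite{Ca,Bl,Mo}. We also use the Main Lemma of \cite{MOV}, in the following form.

\begin{thm}\label{schauder}
Let $G$ be a bounded $C^{1,\beta}$ domain and let $g\in C^{0,\beta}(\overline G)$. The restrictions of $D^2N*(g\chi_G)$ to $G$ and to $\R^n\setminus\overline G$ are of class $C^{0,\beta}$, with norms at most $C\|g\|_{C^{0,\beta}}$. The constant depends only on $n$, $\beta$ and the $C^{1,\beta}$ character of $G$.
\end{thm}

To prove Theorem \ref{BV} we cut $f\chi_\Lambda$ into pieces that live on nearly maximal regular balls. A piece of radius $R$ contributes about $|f|R^{n-1}$ to $|D^3u|$. A compactness argument finds a nearby patch of free boundary which is regular at the same scale. The contributions can therefore be summed against $\int_\Gamma|f|$, and no description of the singular set is needed.

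For Theorem \ref{deg} it is enough to work under Assumption \ref{flat}. Let $U$ be the analytic solution of $LU=f$ with zero Cauchy data on $Z$. Then $U=\tilde a\,d^\kappa$, with $\tilde a$ analytic and positive near $Z$. This gives four \emph{trivial solutions}
$$
U_0=0,\qquad U_+=U\chi_{\{d>0\}},\qquad U_-=U\chi_{\{d<0\}},\qquad U_*=U .
$$
We show that $u$ agrees with one of them to infinite order at all degenerate points outside a set of dimension $n-2$. We also show that agreement to infinite order forces equality. For $U_*$ this follows from a frequency formula. For $U_\pm$ we have no such formula. Instead we show that a difference $u-U_\pm$ of size $\e$ is within about $\e^{1+1/(k+1)}$ of a solution of a linear Dirichlet problem, and that unique continuation survives errors of this size.

\section{Preliminaries}
The first lemma is the usual non-degeneracy estimate, cf. \cite{CKS}.

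\begin{lem}\label{nondeg}
Let $x\in\overline\Omega$. If $|f|\ge b>0$ and $r^2|q|\le1$ in $B_r(x)$, then $\sup_{B_r(x)}|u|\ge br^2/(16n)$.
\end{lem}
\begin{proof}
We may assume $f\ge b$. If the conclusion fails, then $u$ is subharmonic and $\lap u\ge b/2$ in $\{u\ne0\}$. Suppose that $u(y)>0$ for some $y\in B_{r/2}(x)$. The maximum principle for $u-b|\cdot-y|^2/(4n)$ in $\{u>0\}\cap B_{r/2}(y)$ then gives a contradiction. Otherwise $u<0$ in $B_{r/2}(x)$, by the strong maximum principle. The same function with $y=x$ now gives $u(x)\le-br^2/(16n)$.
\end{proof}

\begin{lem}\label{doubling}
Let $l\in\mathbb N$, and let $F>0$ be non-decreasing with $F(2r)\le2^lF(r)$. Suppose that $|Lu|\le F(r)$ in $B_r(y)$ for $r\le r_1$, that $|u|\le Kr_1^2F(r_1)$ in $B_{r_1}(y)$, and that $r_1^2|q|\le c(n,l)$. Then $u_r(x)=u(y+rx)/(r^2F(r))$ satisfies
$$
\sup_{B_2}|u_r|\le C(n,l,K)\big(1+\sup_{B_1}|u_r|\big)\qquad\textup{for }r\le r_1/4 .
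$$
\end{lem}
\begin{proof}
Let $\|u\|_r^2$ be the mean of $u^2$ over $B_r(y)$. Put $\Theta=2^{l+5/2}$ and $b(r)=\max(\|u\|_r,K'r^2F(r))$. We claim that, for $K'$ large and $c(n,l)$ small,
$$
b(2r)\le\Theta b(r)\quad\Longrightarrow\quad b(r)\le\Theta b(r/2).
$$
In a counterexample $b(r)=\|u\|_r$, because $r^2F(r)$ changes by at most a factor $2^{l+2}$ when $r$ is halved. Take counterexamples with $K'\to\infty$ and $r^2q\to0$. A subsequence of $u(y+r\,\cdot)/b(r)$ converges to a harmonic function $h$ in $B_2$ with
$$
\|h\|_2\le\Theta,\qquad\|h\|_1=1,\qquad\|h\|_{1/2}\le\Theta^{-1}.
$$
Now $\|h\|_t^2=\sum_{j\ge0}c_jt^{2j}$ with $c_j\ge0$. Equality in the Cauchy--Schwarz inequality leaves a single term, with $2^j=\Theta$. This is impossible, and the claim follows.

If also $K'\ge4^{l+2}K$, then $b(2r)\le\Theta b(r)$ for $r\in[r_1/4,r_1/2]$, and hence for all smaller $r$. Interior estimates give $\sup_{B_{2r}(y)}|u|\le Cb(4r)\le C\Theta^2b(r)$.
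\end{proof}

\begin{rem}\label{blow}
Let $v_j$ be rescalings as in Lemma \ref{doubling}, with radii tending to zero and with $l,K,r_1$ fixed. Along a subsequence, one of the following holds in $C^1_{\rm loc}(\R^n)$.
\begin{enumerate}
\item $\sup_{B_1}|v_j|\to\infty$, and $v_j/\sup_{B_1}|v_j|$ converges to a harmonic function $h\not\equiv0$.
\item $v_j$ converges to a function $v_\infty$.
\end{enumerate}
Suppose in the second case that the rescaled right hand sides converge locally uniformly to $f_\infty$. Then $\lap v_\infty=f_\infty\chi_{\{v_\infty\ne0\}}$, since $D^2v_\infty=0$ a.e. on $\{v_\infty=0\}$.
\end{rem}

\section{Contact of infinite order implies equality}\label{secUC}
We work under Assumption \ref{flat} and write $u_{y,r}(x)=r^{-\kappa}u(y+rx)$. Suppose that $y_j\in Z$ converges and $r_j\to0$. In suitable coordinates,
$$
r_j^{-k}f(y_j+r_jx)\to a_0x_n^k\quad\textup{with }a_0>0,\qquad (U_\sigma)_{y_j,r_j}\to V_\sigma .
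$$
Here $V_*=a_0x_n^\kappa/(\kappa(\kappa-1))$, $V_\pm=V_*\chi_{\{\pm x_n>0\}}$ and $V_0=0$.

Let $\pi$ be the nearest point projection onto $Z$. For $y\in Z$ put
$$
\varrho(x)^2=|\pi(x)-y|^2+d(x)^2,\qquad \BB_r(y)=\{\varrho<r\}.
$$
The function $\varrho^2$ is smooth and equals $|x-y|^2+O(|x-y|^3)$.

\begin{prop}\label{UC}
Let $y\in Z$ and $\sigma\in\{0,+,-,*\}$. If $\sup_{B_r(y)}|u-U_\sigma|=O(r^K)$ for every $K$, then $u=U_\sigma$ near $y$.
\end{prop}

The case $\sigma=*$ is contained in Proposition \ref{freq} in the Appendix. Replacing $(d,u,f)$ by $(-d,(-1)^ku,(-1)^kf)$ exchanges $+$ and $-$. For the rest of this section we therefore take $\sigma\in\{0,+\}$ and put $z=u-U_\sigma$.

Let $\Xi$ be the closure of the symmetric difference of $\Omega$ and $\{U_\sigma\ne0\}$. Then $|Lz|\le C|d|^k\chi_\Xi$, and $z=0$ in $\{d<0\}\setminus\Xi$. Moreover,
\begin{equation}\label{lower}
\sup_{B_t(x)}|z|\ge ct^\kappa\qquad\textup{if $x\in\Xi$ and $0<t\le|d(x)|/2$.}
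\end{equation}
Indeed, if $U_\sigma(x)\ne0$ then $x\in\Lambda$ and $z(x)=-U(x)$. Otherwise $z=u$ in $B_t(x)$ and Lemma \ref{nondeg} applies.

We need two barrier estimates. For small $\gamma$, the function $9\gamma^2-(2\gamma-d)_+^2$ is non-negative and superharmonic in $\{d>-\gamma\}$, and its Laplacian is at most $-1$ in $\{|d|<\gamma\}$. Hence, for any open set $G\subset\{d>-\gamma\}$ of small diameter,
\begin{equation}\label{bar1}
|L\psi|\le C\gamma^k\chi_{\{|d|\le\gamma\}}\textup{ in }G\quad\Longrightarrow\quad\sup_G|\psi|\le C\big(\sup_{\dd G}|\psi|+\gamma^\kappa\big).
\end{equation}
The term $q\psi$ is absorbed because the diameter is small.

Next suppose that $|d(x^0)|\le\gamma\le\ell/10$, that $|z|\le\e$ in $B_\ell(x^0)$, and that $\Xi\cap B_\ell(x^0)\subset\{|d|\le\gamma\}$. Then
\begin{equation}\label{bar2}
|z|\le C\gamma^\kappa+C\e(|d|+\gamma)/\ell\qquad\textup{in }B_{\ell/2}(x^0).
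\end{equation}
To see this, solve $Lw=0$ in $B_\ell(x^0)\cap\{d>-\gamma\}$ with boundary values $z$, which vanish on $\{d=-\gamma\}$. Then apply the boundary gradient estimate to $w$ and \eqref{bar1} to $z-w$.

By \eqref{lower}, a bound $|z|\le\e$ confines $\Xi$ to a layer of width $C\e^{1/\kappa}$. The next lemma improves the exponent.

\begin{lem}\label{confine}
If $y\in Z$ and $|z|\le\e$ in $B_\rho(y)$, then $|d|^{k+1}\le C\e/\rho$ on $\Xi\cap B_{\rho/4}(y)$.
\end{lem}
\begin{proof}
Let $x^0$ maximize $|d(x)|^{k+1}\dist(x,\dd B_{\rho/2}(y))$ over $\Xi\cap\overline{B_{\rho/2}(y)}$. Put $\gamma=|d(x^0)|$ and $\ell=\dist(x^0,\dd B_{\rho/2}(y))$. It is enough to bound $\gamma^{k+1}\ell/\e$.

Suppose that this quotient tends to infinity along a sequence of triples $(y,\rho,\e)$. By \eqref{lower} we have $\e\ge c\gamma^\kappa$, so $\ell/\gamma\to\infty$. By maximality, $|d|\le2\gamma$ on $\Xi\cap B_{\ell/2}(x^0)$. Thus \eqref{bar2} gives
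$$
\gamma^{-\kappa}|z|\le C+o(1)\big(1+|d|/\gamma\big)\qquad\textup{in }B_{\ell/4}(x^0).
$$
A subsequence of $u_{\pi(x^0),\gamma}$ therefore converges to a solution of $\lap v=a_0x_n^k\chi_{\{v\ne0\}}$ in $\R^n$. Both $v-V_\sigma$ and its Laplacian are bounded, and $v=0$ for $x_n<-2$. By \eqref{lower}, $v\not\equiv V_\sigma$.

For $i<n$, the function $\dd_iv=\dd_i(v-V_\sigma)$ is bounded and continuous, and it is harmonic where it is not zero. So $|\dd_iv|$ is a bounded subharmonic function which vanishes on a half-space. Averaging over large balls gives $\sup|\dd_iv|\le\frac12\sup|\dd_iv|$. Hence $v$ depends only on $t=x_n$.

On a bounded component of $\{|v|+|v'|>0\}\subset\R$, both $t^k$ and $t^{k+1}$ would have integral zero. This is impossible, as one of the exponents is even. So either $v\equiv0$, or the set is a half-line $(t_0,\infty)$ on which
$$
v'=a_0(t^{k+1}-t_0^{k+1})/(k+1).
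$$
Since $v-V_\sigma$ is bounded, $v=V_\sigma$ in both cases, a contradiction.
\end{proof}

Call $w\in C(\overline{\BB_r(y)})$ a \emph{Dirichlet solution} if $Lw=0$ where $d>0$ and $w=0$ where $d\le0$.

\begin{lem}\label{approx}
Let $y\in Z$ and $0<\rho\le r$. If $|z|\le\e$ in the $\rho$-neighborhood of $\BB_r(y)$, then there is a Dirichlet solution $w$ with
$$
\sup_{\BB_r(y)}|z-w|\le C\e\,(\e\rho^{-\kappa})^{1/(k+1)}.
$$
\end{lem}
\begin{proof}
We may assume that $\e\rho^{-\kappa}$ is small, since otherwise $w=0$ works. Let $x\in\Xi$ lie within $\rho/2$ of $\BB_r(y)$. By \eqref{lower}, $|d(x)|\le C\e^{1/\kappa}<\rho/16$. Lemma \ref{confine} in $B_{\rho/4}(\pi(x))$ improves this to
$$
|d(x)|\le\gamma:=C(\e/\rho)^{1/(k+1)}.
$$
Note that $\gamma/\rho$ is small and $\gamma^\kappa\le C\e\gamma/\rho$. By \eqref{bar2} with $\ell=\rho/2$, we get $|z|\le\delta:=C\e\gamma/\rho$ on $\overline{\BB_r(y)}\cap\{d\le0\}$.

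Let $w$ be the Dirichlet solution with boundary values $\operatorname{sign}(z)(|z|-\delta)_+$. Applying \eqref{bar1} in $\BB_r(y)\cap\{d>0\}$ gives $|z-w|\le C\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{UC}]
Suppose that $\sup_{\BB_r(y)}|z|>0$ for every $r>0$. Define $b>1$ by $b^2=1+\frac1{2(k+1)}$, and put $S_j=b^j$ and $\delta_j=1/S_j$. For large $j$ choose $r_j$ with
$$
\sup_{\BB_{r_j}(y)}|z|=e^{-S_j}.
$$
Then $r_j$ decreases to zero, and the hypothesis gives
\begin{equation}\label{flatness}
\log(1/r_j)=o(S_j).
\end{equation}
Apply Lemma \ref{approx} with $r=(1-\delta_j)r_j$ and $\rho=\delta_jr_j/2$. By \eqref{flatness}, for large $j$ we obtain a Dirichlet solution $w_j$ with
$$
|z-w_j|\le\tfrac12e^{-S_{j+2}}\qquad\textup{in }\BB_{(1-\delta_j)r_j}(y).
$$

Let $H$ and $\tau(r)=\log(1/r)+O(1)$ be as in Proposition \ref{convex}, and put $s_j=\tau(r_{j+1})-\tau(r_j)$. Since $\sum s_j=\infty$, there are arbitrarily large $j$ with
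\begin{equation}\label{gap}
s_j\ge S_j^{-1/2}.
\end{equation}
For such $j$ the radii $t_0=(1-2\delta_j)r_j$, $t_1=(1+\delta_j)r_{j+1}$ and $t_2=r_{j+2}$ satisfy $t_0>t_1>t_2$. The function $\Psi=-\frac12\log H_{w_j}$ obeys
$$
\Psi(t_0)\ge S_j-C,\qquad\Psi(t_1)\le S_{j+1}+Cj,\qquad\Psi(t_2)\ge S_{j+2}-C,
$$
where the middle inequality comes from \eqref{supH}. By Proposition \ref{convex}, $\Psi$ is a concave function of $\tau$ up to a uniformly bounded error. Comparing slopes,
$$
\frac{S_{j+2}-S_{j+1}-Cj}{s_{j+1}+C\delta_j}\le\frac{S_{j+1}-S_j+Cj}{s_j-C\delta_j}.
$$
Together with \eqref{gap} this gives $s_{j+1}\ge b\,s_j(1-CS_j^{-1/2})$.

In particular \eqref{gap} passes from $j$ to $j+1$. The numbers $S_j^{-1/2}$ are summable, so $s_j\ge cb^j$ for all large $j$. Then $\log(1/r_j)\ge cS_j$, contrary to \eqref{flatness}.
\end{proof}

\section{Proof of Theorem 1}\label{secBV}
We normalize $M=1$ and assume that the right hand side of the estimate is finite. Then $|u|+|\nabla u|\le C$ in $B_{7/8}$. Fix $\beta$ as in Theorem \ref{thick}. For $x\in B_{7/8}$ let
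$$
R(x)=\sup\{r\le1/16:\ B_r(x)\textup{ is regular}\},
$$
with $R(x)=0$ if there is no such ball. The function $R$ is $1$-Lipschitz. Put $\mathcal R=\Gamma\cap\{R>0\}$.

Near a point of $\mathcal R$, Theorem \ref{schauder} shows that $u$ is $C^2$ up to $\Gamma$ from inside $\Omega$. The boundary value of $D^2u$ is $f\nu\otimes\nu$, where $\nu$ is the unit normal pointing into $\Omega$. The next lemma is a version of the estimate in \cite{BK}.

\begin{lem}\label{kato}
We have $\int_{\mathcal R\cap B_{13/16}}|f|\,d\HH^{n-1}\le C\big(1+|Df|(B_{7/8})\big)$.
\end{lem}
\begin{proof}
In $\Omega$ we have $\lap\dd_iu=\dd_if$. For $t>0$ the functions $(\pm\dd_iu-t)_+$ vanish near $\Lambda$, so by Kato's inequality their Laplacians are at least $-|Df|$. Letting $t\to0$, we find that
$$
\mu=\sum_{i=1}^n\big(\lap|\dd_iu|+|Df|\big)
$$
is a non-negative measure in $B_{7/8}$. Testing with a cutoff function gives $\mu(B_{13/16})\le C(1+|Df|(B_{7/8}))$.

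For $y\in\mathcal R$, the functions $t^{-1}|\dd_iu(y+tx)|$ converge locally uniformly to $|f(y)\nu_i|(x\cdot\nu)_+$ as $t\to0$. Hence $\liminf_{t\to0}t^{1-n}\mu(B_t(y))\ge c|f(y)|$. The density theorem for Radon measures gives $|f|\HH^{n-1}\le C\mu$ on $\mathcal R$.
\end{proof}

\begin{prop}\label{patch}
There is $\eta=\eta(n,\alpha)\in(0,1/100)$ with the following property. If $x\in\Lambda\cap B_{3/4}$ and $0<R(x)^\alpha\le\eta|f(x)|$, then there is $y\in\Gamma$ with
$$
|y-x|\le4R(x)\qquad\textup{and}\qquad R(y)\ge\eta R(x).
$$
\end{prop}
\begin{proof}
Take counterexamples $u_j,f_j,x_j$ with $\eta_j\to0$, and put $r_j=R(x_j)$. Then $r_j\to0$. The functions
$$
v_j(x)=\frac{u_j(x_j+r_jx)}{r_j^2f_j(x_j)}
$$
are solutions whose right hand sides tend to $1$ in $C^{0,\alpha}_{\rm loc}(\R^n)$.

Since $x_j\in\Lambda$, the definition of $R$ shows that, after a rotation, $v_j$ vanishes in $B_{1/4}(-e_n/2)$. We apply Remark \ref{blow} with $F(r)=|f_j(x_j)|+r^\alpha$. A non-zero harmonic function cannot vanish on a ball, so a subsequence of $v_j$ converges to a solution $v_\infty$.

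The free boundary of $v_j$ meets $B_2$, since otherwise $R(x_j)\ge2r_j$. By Lemma \ref{nondeg}, the support of $v_\infty$ meets $\overline{B_2}$. Let $B$ be the largest open ball centered at $-e_n/2$ on which $v_\infty$ vanishes. Choose $y_\infty\in\dd B$ in the support of $v_\infty$, and note that $|y_\infty|\le3$.

By Lemma \ref{nondeg} again, each compact subset of $B$ lies in $\Lambda(v_j)$ for large $j$. Hence there are $y_j\in\Gamma(v_j)$ with $y_j\to y_\infty$. For each fixed $r\le1/4$, the set $\Lambda(v_j)\cap B_r(y_j)$ contains a ball of radius $r/4$ when $j$ is large. The $v_j$ are uniformly bounded in $B_5$, so Theorem \ref{thick} gives regular balls $B_{\eta'}(y_j)$ with $\eta'>0$ independent of $j$. This contradicts $\eta_j\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BV}]
\emph{Step 1: Decomposition.} Choose a maximal disjoint family of balls $B_{R_i/20}(x_i)$ with $x_i\in\Lambda\cap B_{3/4}$ and $R_i=R(x_i)>0$. As $R$ is $1$-Lipschitz, the balls $B_{R_i/8}(x_i)$ cover $\Lambda\cap B_{3/4}\cap\{R>0\}$. For the same reason, the balls $B^i=B_{R_i/2}(x_i)$ have bounded overlap, and those that meet have comparable radii.

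Take smooth $\zeta_i\ge0$ supported in $B_{R_i/4}(x_i)$, with $|D^j\zeta_i|\le CR_i^{-j}$ for $j\le3$. We choose them so that $\sum\zeta_i\le1$, with equality on $\bigcup B_{R_i/8}(x_i)$. Put
$$
\psi_i=N*(\zeta_if\chi_\Lambda).
$$

The set $\{R=0\}$ is contained in $\Gamma$. By Theorem \ref{thick}, $\Lambda$ has density zero at each point of $\{R=0\}\cap\{f\ne0\}$, so this set is Lebesgue null. Consequently $u-v+\sum\psi_i$ is harmonic in $B_{3/4}$. It is also bounded by $C$, so it remains to estimate $\sum|D^3\psi_i|(\R^n)$.

\emph{Step 2: One piece.} We claim that
\begin{equation}\label{piece}
|D^3\psi_i|(\R^n)\le C|D^3v|(B^i)+CR_i^{n-1}\big(|f(x_i)|+R_i^\alpha\big).
\end{equation}
Rescale so that $B^i=B_{1/2}$ and drop the index. It suffices to bound $|D^3\psi|(\R^n)$ by $CQ$, where $Q=|D^3v|(B_{1/2})+\|f\|_{C^{0,\beta}(B_{1/2})}$.

Let $p=n/(n-1)$. By the Sobolev--Poincar\'e inequality, there is a quadratic polynomial $P$ such that $\tilde v=v-P$ satisfies $\|\tilde v\|_{W^{2,p}(B_{1/2})}\le CQ$. In particular $|\lap P|\le CQ$. Now
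$$
\zeta f=\lap(\zeta\tilde v)+g,\qquad g=\zeta\lap P-2\nabla\zeta\cdot\nabla\tilde v-\tilde v\lap\zeta,\qquad\|g\|_{W^{1,p}}\le CQ .
$$
By Calder\'on--Zygmund theory, the function $\phi=N*(\zeta f)=\zeta\tilde v+N*g$ has $|D^3\phi|(B_1)\le CQ$. By Schauder theory, $\|D^2\phi\|_{C^{0,\beta}(B_2)}\le CQ$.

Let $G$ be the subgraph that agrees with $\Lambda$ in $B_{1/2}$. Then $\psi$ is harmonic outside $G$, and $\psi-\phi$ is harmonic inside $G$. Apply Theorem \ref{schauder} to a bounded domain that agrees with $G$ in $B_2$. Interior estimates then bound the third derivatives of these two harmonic functions in $B_1$ by
$$
CQ\big(1+\dist(\cdot,\dd G)^{\beta-1}\big),
$$
which is integrable. The jump of $D^2\psi$ across $\dd G$ is at most $CQ$. Finally, $|D^3\psi|\le CQ|x|^{-n-1}$ outside $B_{1/2}$. This proves \eqref{piece}.

\emph{Step 3: Summation.} By bounded overlap, the first terms on the right of \eqref{piece} sum to at most $C|D^3v|(B_{7/8})$.

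If $R_i^\alpha>\eta|f(x_i)|$, then $|f|\le CR_i^\alpha$ in $B^i$. The second term is then at most
$$
CR_i^{n-1+\alpha}\le C\int_{B^i}|f|^{1-1/\alpha},
$$
and these terms can also be summed by bounded overlap.

For each remaining index take $y_i$ from Proposition \ref{patch}, and put $\Sigma_i=\Gamma\cap B_{\eta R_i/2}(y_i)$. On $\Sigma_i$ we have $\eta R_i/2\le R\le6R_i$ and $|f|\ge|f(x_i)|/2$. Also $\HH^{n-1}(\Sigma_i)\ge cR_i^{n-1}$, because $B_{\eta R_i/2}(y_i)$ is regular. If $y\in\Sigma_i$, then $R_i$ is comparable to $R(y)$ and $|x_i-y|\le5R_i$. Since the balls $B_{R_i/20}(x_i)$ are disjoint, the sets $\Sigma_i$ have bounded overlap. Summing over these indices,
$$
\sum R_i^{n-1}\big(|f(x_i)|+R_i^\alpha\big)\le C\int_{\mathcal R\cap B_{13/16}}|f|\,d\HH^{n-1}.
$$
Lemma \ref{kato} and $|Df|\le C|D^3v|$ now give the first estimate of the theorem. The additive constants are absorbed because $|f|\le1$.

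For Lipschitz $f$, interior $W^{3,2}$ estimates give $|D^3v|(B_{7/8})\le C\|f\|_{C^{0,1}(B_1)}$, and the second estimate follows.
\end{proof}

\begin{rem}
The series $\sum D^3\psi_i$ converges in total variation. So for Lipschitz $f$, the singular part of $D^3u$ in $B_{1/2}$ is exactly $f\,\nu\otimes\nu\otimes\nu\,\HH^{n-1}|_{\mathcal R}$. There is no Cantor part, and the singular points carry no mass.
\end{rem}

\section{Proof of Theorem 2}\label{secdeg}
We first work under Assumption \ref{flat}. Let $A$ be the closed set of points of $\Lambda\cap Z$ that have no neighborhood in which $u$ is a trivial solution. For $y\in A$ put
$$
\e(y,r)=\min\Big(1,\ \min_\sigma r^{-\kappa}\sup_{B_r(y)}|u-U_\sigma|\Big)>0 .
$$

\begin{prop}\label{dimA}
We have $\dim_\HH A\le n-2$.
\end{prop}

The proof combines Federer's dimension reduction with a recursion that trades the size of a set against the smallness of a function. Recursions of this type are used in propagation of smallness; see \cite{LM}.

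\begin{proof}
Suppose that $\HH^s(A)>0$ for some $s>n-2$. By Frostman's lemma, $A$ carries a non-zero measure $\mu$ with $\mu(B_r(x))\le r^s$. We use the quantities $J_y$, $H_y$, $\Phi_y$ and $T_y$ from the Appendix. By Propositions \ref{weiss} and \ref{freq} and Egorov's theorem, there is a compact set $E\subset A$ with $\mu(E)>0$ and the following properties, in which all limits are taken as $r\to0$ and are uniform in $y\in E$.
\begin{enumerate}
\item[(E1)] Either $\sup_{B_1}|u_{y,r}|\to\infty$ on $E$, or $\int_0^rJ_y^2\,dt/t\to0$ on $E$.
\item[(E2)] Either (a) there is $c>0$ with $H_y(r)\ge cr^{2\kappa}$ for all $y\in E$ and $r\le c$, or (b) $\Phi_y(r)\to\lambda(y)\ge\kappa$ and $\int_0^rT_y\,dt/t\to0$ on $E$.
\end{enumerate}
In case (b), $\lambda$ is continuous on $E$.

\medskip
\emph{Step 1: Growth at points of $E$.} Let $\sigma\ne*$ and $z=u-U_\sigma$. We claim that
\begin{equation}\label{growth}
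\sup_{B_t(y)}|z|\le C(t/r)^{3/2}\sup_{B_r(y)}|z|\qquad\textup{for $y\in E$ and $t\le r\le r_0$.}
\end{equation}
By symmetry we may take $\sigma\in\{0,+\}$. Suppose that \eqref{growth} fails at $(y_j,r_j)$ with constant $j$. Choose $t_j\le r_j$ to maximize $t^{-3/2}\sup_{B_t(y_j)}|z|$. The maximum exists because $z\in C^{1,3/4}$ and $z=|\nabla z|=0$ at $y_j$. We have $t_j/r_j\to0$.

Put $m_j=\sup_{B_{t_j}(y_j)}|z|$ and $z_j=z(y_j+t_j\,\cdot)/m_j$. Then
$$
\sup_{B_1}|z_j|=1,\qquad|z_j(x)|\le|x|^{3/2}\quad\textup{for }|x|\le r_j/t_j .
$$
After passing to a subsequence, there are three cases.
\begin{itemize}
\item If $m_jt_j^{-\kappa}\to\infty$, then $z_j$ converges to a harmonic function.
\item If $m_jt_j^{-\kappa}\to0$, then by Lemma \ref{approx} and boundary estimates, $z_j$ converges to a function that is harmonic for $x_n>0$ and zero for $x_n\le0$.
\item If $m_jt_j^{-\kappa}$ has a finite positive limit, then $u_{y_j,t_j}$ converges in $C^1_{\rm loc}$. By (E1) its limit is homogeneous of degree $\kappa$, and hence so is the limit of $z_j$.
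\end{itemize}
In each case the convergence is locally uniform, and the bound $|x|^{3/2}$ forces the limit to vanish. In the first two cases this is Liouville's theorem, applied after odd reflection in the second. This contradicts $\sup_{B_1}|z_j|=1$.

\medskip
\emph{Step 2: A dichotomy.} Fix $s'\in(n-2,s)$. We claim that for each $\eta>0$ there is $\theta\in(0,1/4)$ such that, for $y\in E$ and $r\le\theta$, one of the following holds.
\begin{enumerate}
\item[(i)] $\e(y,r/2)\le\eta\,\e(y,r)$.
\item[(ii)] The set $E\cap B_{r/4}(y)$ is covered by finitely many balls $B_{r_i/4}(y_i)$ centered on it, with $\theta r\le r_i\le r/4$ and $\sum r_i^{s'}\le r^{s'}/2$.
\end{enumerate}
Otherwise take counterexamples $(y_j,r_j)$ with $\theta=1/j$. We may assume that $y_j\to\bar y$ and that the closures of $r_j^{-1}(E-y_j)\cap B_{1/4}$ converge in Hausdorff distance. The limit $E_\infty$ lies in $\{x_n=0\}$ and contains the origin. If $\HH^{s'}(E_\infty)=0$, a finite cover of $E_\infty$ gives (ii) for large $j$. Hence $\HH^{s'}(E_\infty)>0$, and in particular $E_\infty$ spans $\{x_n=0\}$.

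We will use the following observation twice. If a function $w$ is homogeneous of the same degree about $0$ and about $x^*$, then $x^*\cdot\nabla w=0$. So a function that is homogeneous of a fixed degree about every point of $E_\infty$ depends only on $x_n$.

\smallskip
\emph{Case} (b). Put $z_j=(u-U)(y_j+r_j\,\cdot)/H_{y_j}(r_j)^{1/2}$. By \eqref{Hprime} and \eqref{pT},
$$
H_{y_j}(tr_j)/H_{y_j}(r_j)\to t^{2\lambda(\bar y)}
$$
locally uniformly in $t>0$. The frequencies are bounded and $|u-U|$ is a subsolution, so $z_j$ is bounded in $W^{1,2}_{\rm loc}\cap L^\infty_{\rm loc}$. A subsequence converges, weakly in $W^{1,2}_{\rm loc}$ and strongly in $L^2_{\rm loc}$, to some $w\not\equiv0$.

By \eqref{potential}, $\lap z_j+o(1)z_j=b_jz_j$, where $b_j\ge0$ is uniformly bounded on compact subsets of $\{x_n\ne0\}$. By \eqref{pT} and the monotonicity of $r^{n-2}\Pi(r)$, we have $b_jz_j^2\to0$ in $L^1_{\rm loc}$. So $w$ is harmonic for $x_n\ne0$.

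Let $x^*=\lim(y_j'-y_j)/r_j$ with $y_j'\in E$. The local bound on $z_j$ gives $H_{y_j'}(tr_j)\le C_tH_{y_j}(r_j)$, with $C_t$ locally bounded in $t$. Property (b) at $y_j'$ therefore yields $(x-x^*)\cdot\nabla w=\lambda(\bar y)w$. Thus $w$ depends only on $x_n$, and it is affine on each side of $\{x_n=0\}$. Being homogeneous of degree $\lambda(\bar y)>1$, it vanishes. This is a contradiction.

\smallskip
\emph{Case} (a). Apply Remark \ref{blow} to $u_{y_j,r_j}$, with $F(r)=Cr^k$. In the first alternative, $E_\infty\subset\{h=|\nabla h|=0\}$. This is impossible, since that set has dimension at most $n-2$.

So $u_{y_j,r_j}$ converges to a solution. By (E1) the limit is homogeneous of degree $\kappa$ about each point of $E_\infty$. It therefore depends only on $x_n$, and so it equals some $V_\sigma$. By (a), $\sigma\ne*$, and we may assume $\sigma\in\{0,+\}$. With $z=u-U_\sigma$ and $m_j=\sup_{B_{r_j}(y_j)}|z|$, we have $\e(y_j,r_j)=m_jr_j^{-\kappa}$ for large $j$, and this tends to zero.

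By Lemma \ref{approx}, a subsequence of $z(y_j+r_j\,\cdot)/m_j$ converges uniformly in $B_{3/4}$. The limit $w$ is harmonic for $x_n>0$ and zero for $x_n\le0$. By \eqref{growth}, $|w(x)|\le C|x-x^*|^{3/2}$ near each $x^*\in E_\infty$. The odd reflection of $w$ is thus a harmonic function that vanishes with its gradient on $E_\infty$. Since $\HH^{s'}(E_\infty)>0$, we get $w\equiv0$. Hence (i) holds for large $j$, a contradiction.

\medskip
\emph{Step 3: Iteration.} Fix $s''\in(s',s)$, and let $0<\delta\le(s''-s')/\kappa$. To each pair $(y,r)$ we assign children $(y_i,r_i)$. If (ii) holds, they are given by (ii). Otherwise we take $r_i=r/4$ and cover $E\cap B_{r/4}(y)$ by at most $C_n$ balls $B_{r_i/4}(y_i)$ centered on it.

In both cases $B_{r_i}(y_i)\subset B_{r/2}(y)$. In the first case $\e(y_i,r_i)\le(r/r_i)^\kappa\e(y,r)$. In the second, $\e(y_i,r_i)\le2^\kappa\eta\,\e(y,r)$. Choose $\eta$ with $C_n(2^\kappa\eta)^\delta\le1/2$. Then in both cases
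$$
\sum_ir_i^{s''}\e(y_i,r_i)^\delta\le\tfrac12\,r^{s''}\e(y,r)^\delta .
$$

Start from finitely many pairs $(y,\theta)$ whose balls $B_{\theta/4}(y)$ cover $E$, and iterate. Put $K=(s-s'')/\delta$. The pairs of generation $j$ with $\e(y_i,r_i)\ge r_i^K$ satisfy $\sum r_i^s\le C2^{-j}$. By the Borel--Cantelli lemma, $\mu$-a.e. $y\in E$ lies in only finitely many of the corresponding balls.

Each $y\in E$ lies in a chain of balls $B_{r_i/4}(y_i)$, one from each generation, in which consecutive radii have ratios in $[\theta,1/4]$. As $B_{r_i/2}(y)\subset B_{r_i}(y_i)$, we get $\e(y,r)=O(r^K)$ for $\mu$-a.e. $y\in E$. Letting $\delta\to0$ along a sequence, we find a point $y\in E$ at which this holds for every $K$.

Two different trivial solutions differ by at least $cr^\kappa$ somewhere in $B_r(y)$. So the minimizing $\sigma$ in the definition of $\e(y,r)$ is the same for all small $r$. By Proposition \ref{UC}, $u=U_\sigma$ near $y$, which contradicts $y\in A$.
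\end{proof}

\begin{proof}[Proof of Theorem \ref{deg}]
Let $Z_k$ be the set where $f$ vanishes to order exactly $k\ge1$. Near any of its points, $Z_k$ is an analytic subset of a non-singular hypersurface $Z=\{\dd^\gamma f=0\}$, for a suitable multi-index with $|\gamma|=k-1$. Locally, either $Z_k$ has dimension at most $n-2$, or it is all of $Z$. In the latter case $f=a\,d^k$ with $a\ne0$. Thus Assumption \ref{flat} holds for $(u,f)$ or $(-u,-f)$ near every zero of $f$ outside a set of dimension at most $n-2$.

By Proposition \ref{dimA}, $u$ is a trivial solution near every degenerate point outside a set of dimension at most $n-2$. This trivial solution is not $U_0$, since the point lies on $\Gamma$. Hence $\Gamma=Z$ nearby. Finally, the set of degenerate points at which the conclusion of the theorem fails is relatively closed, and we take it as $S$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ess}]
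Only points $x$ with $f(x)\ne0$ remain. We have $\lap u=(f-qu)\chi_{\{u\ne0\}}$, where $f-qu$ is Lipschitz and does not vanish at $x$. By Theorems \ref{thick} and \ref{schauder}, $\Gamma$ is $C^{1,\beta}$ near $x$ and $u$ is $C^2$ up to $\Gamma$. Under these conditions $\Gamma$ is analytic, by the theorem of Kinderlehrer and Nirenberg \cite{KN}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{scat}]
We use the reduction of \cite{CV,SS}. By Rellich's lemma and unique continuation, $u^s$ and $\nabla u^s$ vanish outside $\mathcal D$. After multiplying by a complex constant we may assume $\operatorname{Re}u^i\not\equiv0$. Near $\dd\mathcal D$, the function $u=\operatorname{Re}u^s$ satisfies $Lu=f\chi_{\mathcal D}$, with
$$
q=\omega^2(1+m),\qquad f=-\omega^2m\operatorname{Re}u^i .
$$
Here $f\ne0$ a.e., while $Lu=0$ a.e. on $\{u=0\}$. So $u\ne0$ a.e. in $\mathcal D$ near $\dd\mathcal D$. It follows that \eqref{main} holds there and that $\dd\mathcal D\subset\Gamma$.

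The complement of a Lipschitz domain has positive upper density at each boundary point. By Corollary \ref{ess}, $\Gamma$ is an analytic hypersurface near each point of $\dd\mathcal D\setminus S$. It contains the Lipschitz hypersurface $\dd\mathcal D$, so the two coincide locally.
\end{proof}

\section{Appendix}
We prove the monotonicity formulas used above, under Assumption \ref{flat}. The first is a variant of the formula of Weiss \cite{We}. For $y\in Z$ put
$$
\dot u_{y,r}=r\dd_ru_{y,r}=x\cdot\nabla u_{y,r}-\kappa u_{y,r},\qquad J_y(r)=\|\dot u_{y,r}\|_{L^2(\dd B_1)}.
$$

\begin{prop}\label{weiss}
For each $y\in Z$, either $\sup_{B_1}|u_{y,r}|\to\infty$ as $r\to0$, or $\int_0^{r_0}J_y^2\,dr/r<\infty$.
\end{prop}
\begin{proof}
Write $u_r=u_{y,r}$, $J=J_y$, $h(r)=\|u_r\|_{L^2(\dd B_1)}$ and $P(x)=a(y)(x\cdot\nabla d(y))^k$. Let
$$
W(r)=\int_{B_1}\big(|\nabla u_r|^2+2Pu_r\big)-\kappa\int_{\dd B_1}u_r^2 .
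$$
Integration by parts gives
$$
rW'=2J^2-2\int_{B_1}(\lap u_r-P)\dot u_r .
$$
We have $\dot u_r=0$ on $\Lambda(u_r)$, and $|\lap u_r-P|\le Cr+Cr^2|u_r|$ a.e. elsewhere. Since $|\lap u_r|\le C+Cr^2|u_r|$, the standard $L^2$ estimates give
$$
\|u_r\|_{L^2(B_1)}\le C(1+h),\qquad\|\nabla u_r\|_{L^2(B_1)}\le C(1+h+J).
$$
Hence $rW'\ge J^2-Cr(1+h^2)$.

Let $I=\int_{r_1}^{r_0}J^2dr/r$. As $|rh'|\le J$, we have $h(r)^2\le2h(r_0)^2+2I\log(r_0/r)$ on $[r_1,r_0]$. Therefore
$$
I\le W(r_0)-W(r_1)+C\big(1+h(r_0)^2\big)+Cr_0I ,
$$
and the last term is absorbed for small $r_0$. If the first alternative fails, then $W(r_1)$ is bounded below along a sequence $r_1\to0$, and so $I$ stays bounded.
\end{proof}

The other two formulas are versions of Almgren's frequency formula. Variable coefficients are handled as in \cite{GL}. The use of the sign of the contribution from $\Lambda$ follows Figalli and Serra \cite{FS}.

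Let $z$ be either a Dirichlet solution or $u-U$. In the second case
\begin{equation}\label{potential}
Lz=-f\chi_\Lambda=\frac fU\chi_\Lambda\,z,\qquad0\le\frac fU\le\frac C{d^2}.
\end{equation}
In both cases $L|z|\ge0$.

Fix $y\in Z$ and put $X=\varrho\nabla\varrho/|\nabla\varrho|^2$, so that $DX=\mathrm{Id}+O(\varrho)$. Since $\nabla d\cdot\nabla\varrho^2=2d$, the field $X$ is tangent to $Z$ and
\begin{equation}\label{XU}
X\cdot\nabla U=(\kappa+O(\varrho))U .
\end{equation}
Let $\langle g_1,g_2\rangle=r^{1-n}\int_{\dd\BB_r}g_1g_2|\nabla\varrho|$, with associated norm $\|\cdot\|$. Define
\begin{gather*}
H=\|z\|^2,\qquad D=r^{2-n}\int_{\BB_r}\big(|\nabla z|^2-qz^2\big),\\
\Phi=D/H,\qquad T=\|X\cdot\nabla z-\Phi z\|^2/H .
\end{gather*}
Put $\Pi=r^{2-n}\int_{\Lambda\cap\BB_r}fU\ge0$ if $z=u-U$, and $\Pi=0$ if $z$ is a Dirichlet solution. Let $p=\Pi/H$. We write $H_y,\Phi_y,T_y$ when $z=u-U$, and $H_w$ when $z$ is a Dirichlet solution $w$.

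By Poincar\'e's inequality, $r^{2-n}\int_{\BB_r}|\nabla z|^2\le2D+Cr^2H$. In particular $\Phi\ge-Cr^2$. Green's formula gives $\langle z,X\cdot\nabla z\rangle=D+\Pi$. So $H(r)=0$ forces $z\equiv0$ in $\BB_r$, and otherwise
\begin{equation}\label{pT}
0\le p\le\sqrt T .
\end{equation}
Differentiating $H=r^{-n}\int_{\BB_r}\operatorname{div}(z^2\varrho\nabla\varrho)$ gives
\begin{equation}\label{Hprime}
rH'/H=2\Phi+2p+O(r).
\end{equation}
Rellich's identity for the field $X$ gives
$$
rD'=2\|X\cdot\nabla z\|^2-2r^{2-n}\int_{\BB_r\setminus Z}(X\cdot\nabla z)Lz+O(r)\big(|D|+H\big).
$$
For a Dirichlet solution there is no boundary term on $Z$, since $X$ is tangent to $Z$. For $z=u-U$ we have $\nabla z=-\nabla U$ on $\Lambda$. By \eqref{XU}, the middle term equals $-2(\kappa+O(r))\Pi$ in both cases. Using $\|X\cdot\nabla z\|^2/H=T+\Phi^2+2\Phi p$, we arrive at
\begin{equation}\label{Phiprime}
r\Phi'=2T+2p(\Phi-\kappa)+O(r)\big(1+|\Phi|+p\big).
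\end{equation}

\begin{prop}\label{convex}
There is $C_0$ with the following property. Let $\tau(r)=\int_r^{r_0}e^{-C_0t}dt/t$, and let $w\not\equiv0$ be a Dirichlet solution. Then $\log H_w$ differs by at most $C$ from a convex function of $\tau$. Moreover, for $0<\delta\le1$,
\begin{equation}\label{supH}
\sup_{\BB_r}w^2\le C\delta^{-n}H_w((1+\delta)r),
\end{equation}
provided that $w$ is defined in $\BB_{(1+\delta)r}$. The constants do not depend on $w$.
\end{prop}
\begin{proof}
As $w$ is analytic in $\{d>0\}$, we have $H_w>0$. Here $p=0$, so \eqref{Phiprime} shows that $e^{C_0r}(1+\Phi)$ is non-decreasing in $r$ for a suitable $C_0$. By \eqref{Hprime},
$$
\frac{d}{d\tau}\log H_w=2-2e^{C_0r}(1+\Phi)+O(r).
$$
The main term is non-decreasing in $\tau$, and the error has bounded integral.

Finally, $H_w'\ge-CH_w$. So \eqref{supH} follows from the local maximum principle for the subsolution $|w|$.
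\end{proof}

\begin{prop}\label{freq}
Let $y\in Z$, and suppose that $u-U$ does not vanish identically near $y$. Then one of the following holds.
\begin{enumerate}
\item[(a)] $\liminf_{r\to0}r^{-2\kappa}H_y(r)>0$.
\item[(b)] $\Phi_y(r)$ has a finite limit $\lambda(y)\ge\kappa$ as $r\to0$, and $\int_0^{r_0}T_y\,dr/r<\infty$.
\end{enumerate}
In both cases $u-U$ vanishes at most to finite order at $y$.
\end{prop}
\begin{proof}
Put $\xi=\Phi-\kappa+p$ and $Y=(\Phi-\kappa+C_1r)\,r^{-2\kappa}H$, with $C_1>0$ to be chosen. Where $Y<0$ we have $|\Phi|\le\kappa$. There \eqref{pT}, \eqref{Hprime} and \eqref{Phiprime} give
$$
\frac{rY'}{r^{-2\kappa}H}\ge2\xi^2+C_1r(1+2\xi)-C_2r(1+|\xi|),
$$
with $C_2$ independent of $C_1$. The right hand side is non-negative if $C_1=C_2+1$ and $r_0$ is small. So if $Y(r_1)<0$ for some $r_1\le r_0$, then $Y(r)\le Y(r_1)$ for all $r<r_1$. Since $\Phi\ge-1$, this gives (a).

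Otherwise $\Phi\ge\kappa-C_1r$ for all $r\le r_0$. Then \eqref{pT} and \eqref{Phiprime} give
$$
r\Phi'\ge T-Cr(1+\Phi),
$$
and (b) follows by integration. In this case $\int_0^{r_0}p^2dr/r<\infty$, so \eqref{Hprime} gives $\log H_y(r)=(2\lambda(y)+o(1))\log r$.
\end{proof}

\end{document}
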